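\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\udim}{\overline{\dim}_{B}}

\begin{document}
\title{Furstenberg's Diophantine result and digital complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katz studied the density modulo $1$ of $\{q^na_mb_kx\}$, for irrational $x$,
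when $\{a_m\}$ and $\{b_k\}$ have smooth $p$-adic interpolation. We let
$\{a_m\}$ range over sequences of positive $p$-adic or real dimension, and find
the exact condition on $\{b_k\}$: no fixed nonzero multiple of the sequence may
consist of sums of boundedly many signed powers of $q$. Any infinite set of
powers of an integer $s$ multiplicatively independent of $q$ qualifies. The proof
rests on a Fourier decay theorem for ergodic $\times q$-invariant measures of
positive entropy. This theorem also shows that the images of such a measure
under $\times s^k$ tend to Lebesgue measure along the full sequence, which
answers a question of Johnson and Rudolph. Finally, we show that the factor
$b_k$ cannot be omitted.
\end{abstract}
\maketitle

\section{Introduction}
Write $\T=\mathbb R/\Z$, $\N=\{0,1,2,\dots\}$ and $T_nx=nx\bmod1$, and let
$\lambda$ be Lebesgue measure on $\T$. Throughout, $q\ge2$ is an integer. Our
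starting point is the following theorem from \cite{Fu}.

\begin{thm*}[Furstenberg]
If $s\ge2$ is an integer multiplicatively independent of $q$ and $x$ is
irrational, then $\{q^ns^kx:n,k\in\N\}$ is dense in $\T$.
\end{thm*}

Furstenberg also proposed a stronger statement, recorded as (C1) in \cite{Ly}.

\begin{conj*}
For $s$ as above and every infinite closed $T_q$-invariant set $Z$, the sets
$T_s^kZ$ converge to $\T$ in the Hausdorff metric.
\end{conj*}

The measure-theoretic counterpart is best understood in positive entropy. After
the measure classification of Rudolph \cite{Ru} and Johnson \cite{Jo}, these
authors proved the following.

\begin{thm*}[Johnson--Rudolph \cite{JR}]
For $s$ as above and every ergodic $T_q$-invariant probability measure $\mu$ of
positive entropy, $T_s^k\mu\to\lambda$ along a set of $k$ of Banach density one.
\end{thm*}

They asked whether the exceptional exponents can be eliminated. This was known
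for Bernoulli measures \cite{Ly}, whereas Badea and Grivaux \cite{BG} showed
that it fails for generic non-atomic invariant measures when no entropy
assumption is made. Host \cite{Host}, Lindenstrauss \cite{Li} and
Hochman--Shmerkin \cite{HS} proved that $\{s^ky\}$ equidistributes for
$\mu$-a.e.\ $y$. Meiri \cite{Me} and Lindenstrauss--Meiri--Peres \cite{LMP}
treated other multipliers that are well distributed $p$-adically. Combining the
results of \cite{Me,Li} with the method of \cite{BLMV}, Katz obtained a density
theorem, which we quote for a prime base.

\begin{thm*}[Katz {\cite[Theorem 1.2]{Ka}}]
Let $p$ be prime. Suppose that each of the integer sequences $\{a_m\}$,
$\{b_k\}$ is interpolated by a smooth $p$-adic function with finitely many
critical points in the unit disc. Then $\{p^na_mb_kx:n,m,k\in\N\}$ is dense in
$\T$ for every irrational $x$.
\end{thm*}

We replace the hypothesis on $\{b_k\}$ by a necessary and sufficient one, which
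requires no distribution property at all.

\begin{defn*}
For $n\in\Z$ let $w_q(n)$ be the least $r$ such that
$n=\pm q^{j_1}\pm\dots\pm q^{j_r}$ with $j_i\in\N$. The \emph{complexity} of $n$ is
\[
\kappa_q(n)=\min_{d\ge1}\bigl(d+w_q(dn)\bigr).
\]
\end{defn*}

Our first theorem locates the large Fourier coefficients of an invariant measure.
We write $e(t)=e^{2\pi it}$ and $\hat\mu(n)=\int e(nx)\,d\mu(x)$.

\begin{thm}\label{thm:fourier}
Let $\mu$ be an ergodic $T_q$-invariant probability measure of positive entropy.
For every $\varepsilon>0$, the function $\kappa_q$ is bounded on
$\{n\in\Z:|\hat\mu(n)|\ge\varepsilon\}$. Consequently $T_{b_k}\mu\to\lambda$
weak-$*$ whenever $\kappa_q(b_k)\to\infty$.
\end{thm}

For $A\subset\Z$ and a prime $p$ put
\[
\delta_p(A)=\limsup_{N\to\infty}\frac{\log|A\bmod p^N|}{N\log p}.
\]
Let $\delta_\infty(A)$ be the upper box dimension of the set of \emph{mantissas}
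$|a|q^{-\lfloor\log_q|a|\rfloor}$, where $0\ne a\in A$.

\begin{defn*}
A set or sequence $A$ of integers is \emph{$q$-rich} if $\delta_p(A)>0$ for every
prime $p\mid q$, or if $\delta_\infty(A)>0$.
\end{defn*}

Katz's interpolation hypothesis at $p$ implies $\delta_p>0$
\cite[Theorem 3.1]{Me}. An increasing sequence with $a_{m+1}/a_m\to1$ has
$\delta_\infty=1$. Our main result is the following.

\begin{thm}\label{thm:main}
For a sequence $\{b_k\}$ of integers the following are equivalent.
\begin{itemize}
\item[(a)] $\sup_k\kappa_q(b_k)=\infty$.
\item[(b)] For every $q$-rich sequence $\{a_m\}$ and every irrational $x$, the
set $\{q^na_mb_kx:n,m,k\in\N\}$ is dense in $\T$.
\end{itemize}
If they hold, the set in \textup{(b)} remains dense under the restriction
$k\le\phi(m)$, for any function $\phi$ tending to infinity.
\end{thm}

Condition (a) holds when $\delta_p(\{b_k\})>0$ for a single $p\mid q$, and also
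for every infinite set of powers of $s$ (Lemma~\ref{lem:examples}). So when $q$
is a prime power, Theorem~\ref{thm:main} contains Katz's theorem and weakens both
of its hypotheses. The comparison for other $q$ is made in
Remark~\ref{rem:composite}.

One would like to remove the factor $b_k$ altogether. This is impossible, and the
exponential growth in the definition of $\delta_p$ cannot be relaxed either.

\begin{thm}\label{thm:sharp}\leavevmode
\begin{itemize}
\item[(i)] There are an irrational $x$ and positive integers $a_m$ such that
$\{q^na_mx:n,m\in\N\}$ is nowhere dense, although the mantissas of the $a_m$ are
dense in $[1,q]$ and, for each prime $p\mid q$, the sequence $\{a_m\}$ is
interpolated by an entire $p$-adic function with no critical point in the closed
unit disc.
\item[(ii)] Let $g(N)=o(N)$. There are $A,B\subset\N$ and an irrational $x$ such
that $\{q^nabx:n\in\N,\ a\in A,\ b\in B\}$ is nowhere dense, although $\kappa_q$
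is unbounded on $B$ and $|A\bmod p^N|\ge e^{g(N)}$ for all primes $p\mid q$ and
all large $N$.
\end{itemize}
\end{thm}

Other extensions of Furstenberg's theorem concern sums of products of powers
\cite{Kr}, and more recently full $T_s$-orbits in zero entropy \cite{Ho26} and
random compact sets \cite{Sc}. For the convergence of $T_s^k\mu$, the density-one
theorem is still the result recorded in \cite{BG,BJ}.
Corollary~\ref{cor:full} gives convergence along the full sequence, and proves
the conjecture above for sets of positive dimension. We do not prove it for sets
of dimension zero. Corollary~\ref{cor:sparse} sharpens the sparse density results
of \cite{Ka}.

\section{Proof of Theorem~\ref{thm:fourier}.}
Let $h>0$ be the entropy of $\mu$. As in Hochman's proof of Host's theorem
\cite{Ho22}, we condition on the past of the digit process. Let
$(x_i)_{i\in\Z}$ be the two-sided stationary ergodic process of base-$q$ digits
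of $\mu$, defined on $(\Omega,\mathbb P)$, with shift $S$, so that
$x_i\circ S=x_{i+1}$. Put
\[
\xi_n=\sum_{i\ge1}x_{n+i}q^{-i},\quad J_n=\sum_{i=1}^nx_iq^{n-i},\quad
\cF_n=\sigma(x_i:i\le n),\quad \Pi=\bigcap_{n\in\Z}\cF_n .
\]
Then $\xi_0$ has law $\mu$, the $\sigma$-algebra $\Pi$ is $S$-invariant, and for
$n,j\ge0$,
\begin{equation}\label{eq:cocycle}
q^n\xi_0=J_n+\xi_n,\qquad J_{n+j}=q^jJ_n+J_j\circ S^n .
\end{equation}
Since $J_n$ encodes $x_1,\dots,x_n$, its Shannon entropy satisfies
\begin{equation}\label{eq:entropy}
H(J_n\mid\cF_0)=nh,\qquad H(J_n)=nh+o(n).
\end{equation}
Let $\nu_\omega$ be the conditional law of $\xi_0$ given $\cF_0$. For real
$\theta$ put $\Phi_\theta(\omega)=\int e(\theta t)\,d\nu_\omega(t)$. Then
$|\Phi_\theta-\Phi_{\theta'}|\le2\pi|\theta-\theta'|$, and by \eqref{eq:cocycle},
\begin{equation}\label{eq:cond}
\E[e(\theta q^n\xi_0)\mid\cF_n]=e(\theta J_n)\,\Phi_\theta\circ S^n\qquad(n\ge0).
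\end{equation}

\begin{lem}\label{lem:gamma}
The function $\Gamma=\max_{1\le|\theta|\le q}|\Phi_\theta|$ is almost surely less
than $1$.
\end{lem}
\begin{proof}
By the chain rule and the ergodic theorem,
$-\frac1n\log\mathbb P(x_1,\dots,x_n\mid\cF_0)\to h>0$ almost surely. Hence almost
every $\nu_\omega$ is non-atomic. If $|\Phi_\theta(\omega)|=1$ with $\theta\ne0$,
then $\nu_\omega$ is carried by a coset of $\theta^{-1}\Z$, so it has atoms.
\end{proof}

\subsection{Irrational frequencies.}
The goal of this subsection is the following.

\begin{prop}\label{prop:irr}
If $\beta$ is irrational, then $\|\Phi_{\beta q^R}\|_2\to0$ as $R\to\infty$.
\end{prop}

\begin{defn}
A measurable $W:\Omega\to\mathbb C$ is a \emph{$\beta$-eigenfunction} if
$e(\beta J_n)\,W\circ S^n$ is $\cF_0$-measurable for every $n\ge0$.
\end{defn}

In particular $W$ is $\cF_0$-measurable. We use three properties.
\begin{itemize}
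\item[(E1)] If $W,W'$ are $\beta$-eigenfunctions, then $W\overline{W'}$ is
$\Pi$-measurable. If $c$ is $\Pi$-measurable, then $cW$ is a
$\beta$-eigenfunction.
\item[(E2)] If $W$ is a $\beta$-eigenfunction and $j\ge0$, then $W^{q^j}$ and
$e(\beta J_j)\,W\circ S^j$ are $q^j\beta$-eigenfunctions.
\item[(E3)] If $V$ is a $q\beta$-eigenfunction, then $e(-\beta x_0)\,V\circ S^{-1}$
is a $\beta$-eigenfunction.
\end{itemize}
Property (E1) holds because $f$ is $\Pi$-measurable exactly when all $f\circ S^n$
are $\cF_0$-measurable. Property (E2) follows from \eqref{eq:cocycle}, and (E3)
from $J_n-x_n=qJ_{n-1}$. Proposition~\ref{prop:irr} follows from the next two lemmas.

\begin{lem}
If $\|\Phi_{\beta q^R}\|_2$ does not tend to $0$, then there is a
$\beta$-eigenfunction of modulus one.
\end{lem}
\begin{proof}
Put $W_R=\bigl(e(-\beta J_R)\Phi_{\beta q^R}\bigr)\circ S^{-R}$. By
\eqref{eq:cond}, $\Phi_{\beta q^{R+j}}$ is the conditional expectation of
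$e(\beta q^RJ_j)\,\Phi_{\beta q^R}\circ S^j$ given $\cF_0$. Using
$J_{R+j}=q^RJ_j+J_R\circ S^j$ and Pythagoras' theorem, we get
\begin{align*}
\|W_{R+j}-W_R\|_2^2
&=\bigl\|\Phi_{\beta q^{R+j}}-e(\beta q^RJ_j)\,\Phi_{\beta q^R}\circ S^j\bigr\|_2^2\\
&=\|\Phi_{\beta q^R}\|_2^2-\|\Phi_{\beta q^{R+j}}\|_2^2 .
\end{align*}
So $W_R$ converges in $L^2$ to some $W$, and $W\neq0$ by hypothesis. For
$R\ge n$ the function
\[
e(\beta J_n)\,W_R\circ S^n=\bigl(e(-\beta q^nJ_{R-n})\Phi_{\beta q^R}\bigr)\circ S^{n-R}
\]
is $\cF_0$-measurable. Hence $W$ is a $\beta$-eigenfunction.

By (E1), the set $E=\{W\ne0\}$ belongs to $\Pi$, and we may normalize $W$ so that
$|W|=1_E$. By (E2) and (E3), $e(-\beta x_0)\,W^q\circ S^{-1}$ is a
$\beta$-eigenfunction of modulus $1_{SE}$. Iterating gives $\beta$-eigenfunctions
$W^{(j)}$ of modulus $1_{S^jE}$ for all $j\ge0$. By ergodicity the sets $S^jE$
cover almost all of $\Omega$. The function equal to $W^{(j)}$ on
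$S^jE\setminus\bigcup_{i<j}S^iE$ is then a $\beta$-eigenfunction of modulus one.
\end{proof}

The next lemma was suggested by the theorem of Jordan and Rapaport \cite{JoRa},
which implies that ergodic $\times q$-invariant measures on $\T^2$ have no
exceptional irrational projections. The use of convergents goes back to an
observation of Shmerkin and Solomyak recorded in \cite{Ho14}. Our proof needs
only Shannon entropy.

\begin{lem}
If there is a $\beta$-eigenfunction of modulus one, then $\beta\in\Q$.
\end{lem}
\begin{proof}
Write the eigenfunction as $e(y)$ with $y:\Omega\to\T$, and put $y_j=y\circ S^j$.
For $t\in\T$, let $D_n(t)$ be the interval $[iq^{-n},(i+1)q^{-n})$ containing $t$,
and let $\|t\|$ be the distance from $t$ to $0$. We first prove
\begin{equation}\label{eq:small}
H(D_n(y)\mid\Pi)=o(n).
\end{equation}
By (E1) and (E2), there are $\Pi$-measurable $c_j$ with
\[
q^jy=y_j+\beta J_j+c_j\pmod1\qquad(j\ge0).
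\]
Put $V_j=D_2(y_j)$. Given $\Pi$, $J_n$ and $V_0,\dots,V_n$, each point $q^jy$ with
$j\le n$ is confined to an arc of length $q^{-2}$. Now $\|qt\|=q\|t\|$ whenever
$\|t\|\le q^{-2}$. Hence $y$ is confined to a set of diameter at most $q^{-n-2}$,
and $D_n(y)$ has at most two possible values. Therefore
\[
H(D_n(y)\mid J_n,\Pi)\le\log2+\sum_{j=0}^nH(V_j\mid J_n)
\le\log2+\sum_{j=0}^nH(V_0\mid x_{1-j},\dots,x_0).
\]
The right side is $o(n)$, because $V_0$ is $\cF_0$-measurable and so the summands
tend to $0$. Since $D_n(y)$ is also $\cF_0$-measurable, \eqref{eq:entropy} gives
\begin{align*}
H(D_n(y)\mid\Pi)-H(D_n(y)\mid J_n,\Pi)&=H(J_n\mid\Pi)-H(J_n\mid D_n(y),\Pi)\\
&\le H(J_n)-H(J_n\mid\cF_0)=o(n).
\end{align*}
This proves \eqref{eq:small}.

Suppose that $\beta$ is irrational. Let $N$ be the denominator of a convergent of
$\beta$, and put $n=\lfloor\log_qN\rfloor$. For $0<|j|<q^n$ we have
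$\|j\beta\|>1/(2N)\ge q^{-n-2}$. Since $y_n+\beta J_n$ is $\cF_0$-measurable and
$0\le J_n<q^n$, the integer $J_n$ is determined by $\cF_0$ and $D_{n+2}(y_n)$. Thus
\[
nh=H(J_n\mid\cF_0)\le H(D_{n+2}(y_n)\mid\Pi)=H(D_{n+2}(y)\mid\Pi).
\]
This holds for arbitrarily large $n$, contradicting \eqref{eq:small}.
\end{proof}

\subsection{Rational frequencies.}\label{sub:rational}
We clear denominators by passing to a finite extension. Fix $d\ge1$ coprime to
$q$. On $\Omega\times\Z/d\Z$, with the product of $\mathbb P$ and the uniform
measure, consider the invertible measure-preserving map
$\tilde S(\omega,\rho)=(S\omega,q\rho+x_1)$. The $\T$-valued function
$\zeta=(\rho+\xi_0)/d$ satisfies $d\zeta=\xi_0$ and $\zeta\circ\tilde S=q\zeta$.

The $\sigma$-algebras $\cG_n=\cF_n\vee\sigma(\rho\circ\tilde S^n)$ increase with
$n$, and $\cG_n=\cF_n\vee\sigma(\rho)$ for $n\ge0$. Their intersection $\cT$ is
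$\tilde S$-invariant. For $u\in\Z$ put
\[
P(u)=\E[e(u\zeta)\mid\cT].
\]
Then $|P(u)|\le1$, and $\hat\mu(b)=\E P(db)$ for $b\in\Z$.

\begin{lem}\label{lem:P}
Let $u\in\Z$.
\begin{itemize}
\item[(a)] For $n\ge0$ we have
$|P(u)|\le\E\bigl[\,|\Phi_{u/(dq^n)}|\circ S^n\bigm|\cT\bigr]$.
\item[(b)] If $n_k\to\infty$ and $v_k$ are integers with $v_k=o(q^{n_k})$, then
\[
\|P(uq^{n_k}+v_k)-P(uq^{n_k})P(v_k)\|_1\to0 .
\]
\end{itemize}
\end{lem}
\begin{proof}
Since $\rho$ is independent of the digits, \eqref{eq:cond} gives
$|\E[e(u\zeta)\mid\cG_n]|=|\Phi_{u/(dq^n)}|\circ S^n$. This implies (a).

For (b), fix $L$. Truncating $\xi_0$ after $n_k-L$ digits shows that $e(v_k\zeta)$
is uniformly within $2\pi|v_k|q^{L-n_k}=o(1)$ of a $\cG_{n_k-L}$-measurable
function of modulus one. Moreover,
\[
\E[e(uq^{n_k}\zeta)\mid\cG_{n_k-L}]=\E[e(u\zeta)\mid\cG_{-L}]\circ\tilde S^{n_k},
\qquad P(uq^{n_k})=P(u)\circ\tilde S^{n_k}.
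\]
Conditioning first on $\cG_{n_k-L}$ and then on $\cT$, we see that the upper limit
of the norm in (b) is at most $\|\E[e(u\zeta)\mid\cG_{-L}]-P(u)\|_1$. This tends
to $0$ as $L\to\infty$, by the reverse martingale theorem.
\end{proof}

\subsection{Conclusion of the proof.}
Suppose that $|\hat\mu(b_k)|\ge\varepsilon$ for all $k$, while
$\kappa_q(b_k)\to\infty$. By Lemma~\ref{lem:gamma} we can fix $r\ge1$ with
$\E\Gamma^r<\varepsilon$.

We remove leading blocks of digits from $b_k$ one at a time, passing to
subsequences as needed. Put $\theta_k^0=b_k$. Suppose that for some $t<r$ we have
\[
b_k=\sum_{i=1}^t\beta_iq^{n_{k,i}}+\theta_k^t,\qquad
\beta_i\in\Q,\quad n_{k,i}\in\N .
\]
If $d'$ is a common denominator of the $\beta_i$, then
$w_q(d'b_k)\le\sum_i|d'\beta_i|+|d'\theta_k^t|$. Hence $|\theta_k^t|\to\infty$.
Put $n_{k,t+1}=\lfloor\log_q|\theta_k^t|\rfloor$, and pass to a subsequence along which
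\[
\theta_k^tq^{-n_{k,t+1}}\to\beta_{t+1},\qquad1\le|\beta_{t+1}|\le q .
\]
If $\beta_{t+1}$ is irrational, stop. Otherwise continue with
$\theta_k^{t+1}=\theta_k^t-\beta_{t+1}q^{n_{k,t+1}}$, which is $o(q^{n_{k,t+1}})$.
The process ends either with $t=r$, or with $t<r$ and $\beta_{t+1}$ irrational.

Choose $d$ coprime to $q$ and $c\in\N$ such that $u_i=d\beta_iq^c$ is an integer
for every $i\le t$, and use the extension of \S\ref{sub:rational}. For large $k$,
\[
d\theta_k^{i-1}=u_iq^{n_{k,i}-c}+d\theta_k^i\qquad(1\le i\le t),
\]
and all the terms are integers. Applying Lemma~\ref{lem:P}(b) $t$ times gives
\begin{equation}\label{eq:product}
\varepsilon\le\limsup_{k\to\infty}\,
\E\Bigl[|P(d\theta_k^t)|\prod_{i=1}^t|P(d\beta_iq^{n_{k,i}})|\Bigr].
\end{equation}

Suppose that $t=r$. Lemma~\ref{lem:P}(a) with $n=n_{k,i}$ gives
$\|P(d\beta_iq^{n_{k,i}})\|_r\le\|\Gamma\|_r$. By H\"older's inequality the right
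side of \eqref{eq:product} is at most $\E\Gamma^r<\varepsilon$, a contradiction.

Suppose that $\beta_{t+1}$ is irrational. For any fixed $R$, Lemma~\ref{lem:P}(a)
with $n=n_{k,t+1}-R$ and the continuity of $\Phi_\theta$ in $\theta$ give
\[
\varepsilon\le\limsup_{k\to\infty}\|P(d\theta_k^t)\|_1\le\|\Phi_{\beta_{t+1}q^R}\|_1 .
\]
This contradicts Proposition~\ref{prop:irr}, and the first assertion is proved.

Finally, $\kappa_q(b)\le|\ell|\,\kappa_q(\ell b)$ for every integer $\ell\neq0$.
So $\kappa_q(b_k)\to\infty$ implies $\hat\mu(\ell b_k)\to0$ for every $\ell\ne0$,
which means that $T_{b_k}\mu\to\lambda$. \qed

\section{Invariant measures from $q$-rich sequences.}
This section adapts the difference set method of \cite{BLMV} and \cite[\S3]{Ka}.
Fix an irrational $x$, and let $X$ be the closure of $\{q^nx:n\in\N\}$ in $\T$.

\begin{prop}\label{prop:measure}
Let $\{a_m\}$ be $q$-rich, and let $Z_M$ be the closure of
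$\{q^na_mx:n\in\N,\ m\ge M\}$. Then $\bigcap_MZ_M$ supports an ergodic
$T_q$-invariant probability measure of positive entropy.
\end{prop}

The following lemma is essentially \cite[Proposition 3.6]{Ka}. We write $v_p$ for
the $p$-adic valuation.

\begin{lem}\label{lem:pair}
There are a prime $p\mid q$ and integers $\ell_n$ such that $\ell_nq^{-n}\in X-X$
and $v_p(\ell_n)<v_p(q)$ for all $n\ge1$.
\end{lem}
\begin{proof}
Call a word \emph{recurrent} if it occurs infinitely often in the base-$q$
expansion of $x$. Each recurrent word has recurrent extensions on both sides.
Suppose that there were equally many recurrent words of lengths $L$ and $L+1$.
Then the recurrent right extension of a word of length $L$ would be unique. All
words of length $L+1$ occurring far enough out are recurrent, so the expansion
would be eventually periodic, which it is not.

Hence, for each $L$, two recurrent words of length $L+1$ differ only in their
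first letter. By compactness there are two-sided sequences $z,z'$, all of whose
subwords are recurrent, with $z_0\ne z_0'$ and $z_i=z_i'$ for $i>0$. The points
$\sum_{i\ge1}z_{i-n}q^{-i}$ and $\sum_{i\ge1}z'_{i-n}q^{-i}$ lie in $X$. Their
difference is $\ell_nq^{-n}$ with $\ell_n\equiv z_0-z_0'\pmod q$. Take $p$ with
$v_p(z_0-z_0')<v_p(q)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Put $A=\{a_m\}$ and $A_M=\{a_m:m\ge M\}$. These sets have the same $\delta_p$ and
$\delta_\infty$. The set $Z_M-Z_M$ is symmetric and $T_q$-invariant, and it
contains $a(X-X)$ for every $a\in A_M$. We claim that its upper box dimension is
at least some $c>0$ independent of $M$.

Suppose that $\delta_p(A)>0$ for the prime of Lemma~\ref{lem:pair}, and put
$v=v_p(q)$. If $a\ell_n\equiv a'\ell_n\pmod{q^n}$, then
$a\equiv a'\pmod{p^{v(n-1)}}$. So $Z_M-Z_M$ contains at least
$|A_M\bmod p^{v(n-1)}|$ points that are $q^{-n}$-separated. We may take
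$c=\delta_p(A)\,v\log p/\log q$.

Suppose instead that $\delta_\infty(A)>0$. Let $F\subset A_M\setminus\{0\}$ be
finite, and write $|a|=\beta(a)q^{j(a)}$, where $\beta(a)$ is the mantissa. Since
$X$ is infinite, $X-X$ contains arbitrarily small positive numbers. Choose one of
the form $\eta=\tau q^{-j}$, with $q^{-3}\le\tau<q^{-2}$ and
$j\ge\max_{a\in F}j(a)$. For $a\in F$, the number
$\tau\beta(a)=q^{j-j(a)}|a|\eta$ lies in $[0,\frac12]$ and belongs to $Z_M-Z_M$.
Thus every $\gamma$-separated set of mantissas yields a $q^{-3}\gamma$-separated
subset of $Z_M-Z_M$ of the same size. We may take $c=\delta_\infty(A)$.

It follows that $\udim Z_M\ge c/2$. For a closed $T_q$-invariant set, the box and
Hausdorff dimensions both equal the topological entropy divided by $\log q$
\cite[Proposition III.1]{Fu}. By the variational principle, $Z_M$ carries an
invariant measure $\mu_M$ of entropy at least $\frac c3\log q$. Entropy is upper
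semicontinuous on $T_q$-invariant measures, since $T_q$ is expansive. So a
weak-$*$ limit point of $(\mu_M)$ has positive entropy and is supported on
$\bigcap_MZ_M$. One of its ergodic components has the required properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}.}
Assume (a). Let $\{a_m\}$ be $q$-rich, $x$ irrational and $\phi(m)\to\infty$. Let
$C$ be the closure of $\{q^na_mb_kx:k\le\phi(m)\}$, and let $\mu$ be the measure
of Proposition~\ref{prop:measure}. For each $k$ there is an $M$ with
$\phi(m)\ge k$ for all $m\ge M$. Then $b_kZ_M\subset C$, so $T_{b_k}\mu$ is
supported on $C$. By Theorem~\ref{thm:fourier}, a subsequence of these measures
tends to $\lambda$. Hence $C=\T$. This proves (b) and the last assertion.

Now assume that $\kappa_q(b_k)\le\kappa$ for all $k$, with $\kappa\in\N$. Taking
$d=\kappa!$ and $r=\kappa d$, we have
\begin{equation}\label{eq:bounded}
w_q(db_k)\le r\qquad\text{for all }k .
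\end{equation}
Choose $Q=q^L>2^r$. Let $K\subset\T$ consist of the points with a base-$Q$
expansion in the digits $0$ and $1$, and put $K'=\bigcup_{i<L}q^iK$. Then $K'$ is
closed and $T_q$-invariant, contains $0$, and has box dimension
$\log2/\log Q<1/r$. So the set $K''$ of sums of $r$ elements of $K'\cup(-K')$ is
closed and has box dimension less than $1$. By \eqref{eq:bounded},
$db_kK'\subset K''$ for all $k$.

Let $G=\N\cap\bigcup_{j\ge1}[4^{j-1},3\cdot4^{j-1})$, and put
\[
A=\Bigl\{\sum_{i\in F}Q^i:F\subset G\text{ finite}\Bigr\},\qquad
y=\sum_{j\ge1}Q^{-4^j}.
\]
The number $y$ is irrational. If $i\in G$ and $i<4^j$, then $4^{j-1}<4^j-i<4^j$.
So for $a\in A$ the negative powers of $Q$ occurring in the product $ay$ are
distinct, and $ay\in K$.

For $p\mid q$, distinct subsets of $G\cap[0,N)$ give distinct residues modulo
$p^{Nv_p(Q)}$. Also $|G\cap[0,N)|\ge N/2$ for $N=4^j$, $j\ge1$. Thus $A$ is
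$q$-rich. With $x=dy$, all the points $q^nab_kx$ lie in $K''$, so (b) fails. \qed

\begin{rem}
The condition $\kappa_q(b_k)\to\infty$ in Theorem~\ref{thm:fourier} is also sharp.
Suppose that \eqref{eq:bounded} holds along a subsequence, and let $\nu$ be an
ergodic measure of positive entropy on $K'$. Then $\mu=T_d\nu$ is ergodic of
positive entropy, and $T_{b_k}\mu$ is supported on $K''$ along that subsequence.
\end{rem}

We next give sequences satisfying (a). We use the $S$-unit theorem \cite{Ev}: if
$U$ is a finitely generated subgroup of $\Q^\times$, then $z_1+\dots+z_r=1$ has
only finitely many solutions in $U^r$ with no vanishing subsum.

\begin{lem}\label{lem:examples}\leavevmode
\begin{itemize}
\item[(i)] Let $B\subset\Z$ and let $p\mid q$ be prime. If $\delta_p(B)>0$, or if
the closure of $B$ in $\Z_p$ is uncountable, then $\kappa_q$ is unbounded on $B$.
\item[(ii)] If $s\ge2$ is multiplicatively independent of $q$, then
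$\kappa_q(s^k)\to\infty$.
\end{itemize}
\end{lem}
\begin{proof}
(i) The set $\{0\}\cup\{\pm q^j:j\in\N\}$ is countable and compact in $\Z_p$, and
it meets at most $2N+1$ classes modulo $p^N$. If $\kappa_q$ is bounded on $B$, then
by \eqref{eq:bounded} $dB$ lies in its $r$-fold sumset. So $B$ has countable
closure, and $|B\bmod p^N|\le d(2N+1)^r$.

(ii) Otherwise there are $d$ and $r$ with $w_q(ds^k)=r$ for infinitely many $k$.
A shortest representation $ds^k=\pm q^{j_1}\pm\dots\pm q^{j_r}$ has no vanishing
subsum. Divide it by $ds^k$ and apply the $S$-unit theorem with
$U=\langle-1,d,q,s\rangle$. Then $q^{j_1}s^{-k}$ takes the same value for two
different $k$, contradicting multiplicative independence.
\end{proof}

\begin{rem}\label{rem:composite}
When $q$ has several prime factors, \cite[Theorem 1.2]{Ka} is stated with
$\{a_m\}$ interpolated at only one of them. Its proof in \cite[\S3.3]{Ka} uses
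that $\ell_n/\gcd(\ell_n,q)$ is a unit modulo $q^n$. We could not verify this: for
$q=6$, the argument does not exclude that $\ell_n$ is an odd multiple of $3^n$.
We neither use nor reprove that case.

Our condition on $\{b_k\}$ is sufficient for every $q$, as soon as the closure of
$\{q^na_mx\}$ has positive dimension. Also, only the prime of
Lemma~\ref{lem:pair} is used in Proposition~\ref{prop:measure}, and the two
sequences can be interchanged. So $\{q^na_mb_kx\}$ is dense whenever both
sequences have unbounded complexity and, for each prime $p\mid q$, at least one of
them has $\delta_p>0$.
\end{rem}

In the two corollaries, $s\ge2$ is multiplicatively independent of $q$.

\begin{cor}\label{cor:full}
If $\mu$ is an ergodic $T_q$-invariant probability measure of positive entropy,
then $T_s^k\mu\to\lambda$ as $k\to\infty$. If $Z$ is a closed $T_q$-invariant set
of positive Hausdorff dimension, then $T_s^kZ\to\T$ in the Hausdorff metric.
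\end{cor}
\begin{proof}
The first claim follows from Theorem~\ref{thm:fourier} and
Lemma~\ref{lem:examples}(ii). For the second, apply the first to an ergodic
measure of positive entropy on $Z$. It shows that each open arc meets $T_s^kZ$
for all large $k$.
\end{proof}

\begin{cor}[Sparse density]\label{cor:sparse}
Let $x$ be irrational, let $\phi(m)\to\infty$, and let $\{v_k\}\subset\N$ be any
strictly increasing sequence.
\begin{itemize}
\item[(i)] The set $\{2^n3^{3^m+v_k}x:n,m\in\N,\ k\le\phi(m)\}$ is dense in $\T$.
\item[(ii)] If $\{u_m\}\subset\N$ and $\{u_m\log_qs\}$ is dense modulo $1$, then
the set $\{q^ns^{u_m+v_k}x:n,m\in\N,\ k\le\phi(m)\}$ is dense in $\T$.
\item[(iii)] For any $\psi(N)\to\infty$ there is a set $M\subset\N$, independent of
$x$, such that $|M\cap[0,N]|\le\psi(N)$ for large $N$ and
$\{q^ns^mx:n\in\N,\ m\in M\}$ is dense in $\T$.
\end{itemize}
\end{cor}
\begin{proof}
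The order of $3$ modulo $2^N$ is $2^{N-2}$ for $N\ge3$. So $\{3^{3^m}\}$ meets
$2^{N-4}$ classes modulo $2^N$ for $N\ge5$, and is $2$-rich. In (ii), the
mantissas of $s^{u_m}$ are dense. Both claims therefore follow from
Theorem~\ref{thm:main} and Lemma~\ref{lem:examples}(ii). The sequence $\{u_m\}$ in
(ii) can be chosen to increase as fast as we like, and then $M=\{u_m+u_k\}$
gives (iii).
\end{proof}

Part (iii) replaces the iterated logarithm of \cite{Ka} by any function tending
to infinity. For general integer sequences such sparseness is known
\cite{AHK,Bo}. Here it is attained inside the semigroup generated by $q$ and $s$.

\section{Proof of Theorem~\ref{thm:sharp}.}
Put $Q=q^3\ge8$. Call a non-negative integer \emph{good} if its base-$Q$ expansion
omits the digit $2$. Let $Y\subset\T$ be the set of points with a base-$Q$
expansion that omits this digit. The set $Y\cup qY\cup q^2Y$ is closed, null and
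$T_q$-invariant. So it suffices to arrange $a_mx\in Y$ in part (i), and $abx\in Y$
in part (ii).

\subsection{The factor $b_k$ cannot be omitted.}
The digits of $x$ will form a Toeplitz sequence. For $F\subset\{1,2,\dots\}$ write
$\sigma(F)=\sum_{n\in F}Q^{-n}$.

\begin{lem}\label{lem:good}
Let $u_1,\dots,u_4\in\N$, and let $D\ge1$ be coprime to $Q$. Every class modulo
$D$ contains some $w'\in\N$ such that all the numbers $w'+u_i$ are good.
\end{lem}
\begin{proof}
Take $N$ with all $u_i<Q^N$. Choose the digits of $w'$ in positions $0,\dots,N-1$
successively. At each step each $i$ excludes one value, and $Q>4$. The resulting
sums are less than $2Q^N$, so they are good. Now adjust the residue of $w'$ by
adding distinct powers $Q^j\equiv1\pmod D$ with $j>N$.
\end{proof}

\begin{lem}\label{lem:step}
Let $z$ be a rational number whose denominator $D$ is coprime to $Q$, and let
$c,u\ge1$ be integers. There are $w,w'\in\N$ with the following property. For all
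large $\ell$ with $t=Q^\ell\equiv1\pmod D$, the integer $a=u+w't+wt^2+ut^4$ satisfies
\[
a\bigl(z+\sigma(c+2\ell\N)+\sigma(F)\bigr)\in Y
\qquad\text{for every }F\subset c+\ell+6\ell\N .
\]
\end{lem}
\begin{proof}
Choose $j$ with $w=Q^j-2u\ge0$. By Lemma~\ref{lem:good}, choose
$w'\equiv-Q^j\pmod D$ such that $w'$, $w'+u$, $w'+w$ and $w'+Q^j$ are good. Let
$\ell\ge c$ and $t>w'+Q^j$. Then $a\equiv Q^j+w'\equiv0\pmod D$, so $az\in\Z$.

Write $a=\sum_{l=0}^4\alpha_lt^l$ with $(\alpha_l)=(u,w',w,0,u)$. For some
$F'\subset\N$,
\[
a\bigl(\sigma(c+2\ell\N)+\sigma(F)\bigr)
=Q^{-c}\sum_{l=0}^4\alpha_lt^l\Bigl(\sum_{n\ge0}t^{-2n}+\sum_{n\in F'}t^{-1-6n}\Bigr).
\]
Terms with a positive power of $t$ are integers. So modulo $1$ this equals
$Q^{-c}\sum_{i\ge0}C_it^{-i}$, where $C_i$ is the coefficient of $t^{-i}$. The first
sum in parentheses contributes $\alpha_0+\alpha_2+\alpha_4=Q^j$ to $C_i$ for even
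$i$, and $\alpha_1+\alpha_3=w'$ for odd $i$. The second contributes at most one
$\alpha_l$, with $l\not\equiv i\pmod2$. Hence
\[
C_i\in\{Q^j,\ Q^j+w',\ w',\ w'+u,\ w'+w\}.
\]
These numbers are good and less than $t$. There are thus no carries between
blocks, and the digit $2$ does not occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(i)}]
Start with $z_0=0$ and $c_0=M_0=1$. At stage $m$ we have a rational $z_m$ with
denominator coprime to $Q$, a progression $P_m=c_m+M_m\N$, and the integers
$a_0,\dots,a_{m-1}$. We want the finite difference
$\Delta_m=\sum_{i=0}^m(-1)^{m-i}\binom mia_i$ to satisfy
\begin{equation}\label{eq:mahler}
\Delta_m\equiv\begin{cases}1,&m=1,\\0,&m\ne1,\end{cases}\pmod{Q^{(m+1)^2}}.
\end{equation}
This prescribes a residue class for $a_m$. Enumerate the open subintervals of
$(1,q)$ with rational endpoints. Choose $u\ge1$ in the prescribed class, with
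mantissa in the $m$th interval.

Apply Lemma~\ref{lem:step} to $z_m$, $c_m$ and $u$. Take $\ell=\ell_m$ divisible by
$(m+1)!\,M_m$, and let $a_m$ be the resulting integer $a$. We have
$a\equiv u\pmod t$, and $a/(ut^4)\to1$ as $\ell\to\infty$. So for large $\ell_m$,
\eqref{eq:mahler} holds and the mantissa of $a_m$ lies in the $m$th interval. Put
\[
E_m=c_m+2\ell_m\N,\quad z_{m+1}=z_m+\sigma(E_m),\quad
c_{m+1}=c_m+\ell_m,\quad M_{m+1}=6\ell_m .
\]
Since $\sigma(E_m)=Q^{2\ell_m-c_m}/(Q^{2\ell_m}-1)$ and $\ell_m\ge c_m$, the
denominator of $z_{m+1}$ is coprime to $Q$. The sets $E_m$ and $P_{m+1}$ are
disjoint subsets of $P_m$.

Let $x=\sum_m\sigma(E_m)$. For each $m$ we have $x=z_m+\sigma(E_m)+\sigma(F)$ with
$F\subset P_{m+1}$, so $a_mx\in Y$. The base-$Q$ digits of $x$ equal $1$ on
$c_m+2\ell_m\N$ and $0$ on $c_m+3\ell_m+6\ell_m\N$. Hence no divisor of $\ell_m$ is
an eventual period. Every positive integer divides some $\ell_m$, so $x$ is
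irrational.

Finally, let $p\mid q$ and put $f(z)=\sum_m\Delta_m\binom zm$, so that $f(m)=a_m$.
By \eqref{eq:mahler} and $v_p(m!)\le m$,
\[
f(z)=z+\sum_{m\ge0}\gamma_m\,z(z-1)\cdots(z-m+1),\qquad v_p(\gamma_m)\ge(m+1)^2 .
\]
The series converges uniformly on every $p$-adic disc, so $f$ is entire. The Taylor
coefficients of $f(z)-z$ lie in $p\Z_p$, so $|f'|_p=1$ on the closed unit disc.
\end{proof}

\begin{rem}
In this example, $\{q^na_mbx:n,m\in\N,\ b\in B\}$ is nowhere dense for every finite
$B\subset\Z$. So $\phi$ cannot be bounded in Theorem~\ref{thm:main}. Also, since
the mantissas are dense, consecutive elements of $\{q^na_m\}$ have ratio tending
to $1$. By \cite[Theorem 1.1]{Ka}, the product of two such sequences and an
unbounded sequence sends every irrational to a dense set. The example shows that
one of the two cannot be replaced by $\{q^n\}$.
\end{rem}

\subsection{Subexponential growth does not suffice.}
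\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(ii)}]
Partition $\N$ into infinite sets $I_1,I_2,I_3$. Let $G_i$ be the set of finite
sums of distinct powers $2^j$ with $j\in I_i$. Comparing binary digits shows that
the map $(n_1,n_2,n_3)\mapsto n_1+n_2-n_3$ is injective on $G_1\times G_2\times G_3$.

Let $A$ and $B$ be the sets of finite sums of distinct powers $Q^n$, with $n\in G_1$
and $n\in G_2$ respectively. Put $x=\sum_{n\in G_3}Q^{-n}$. Each product $abx$ is a
sum of distinct powers of $Q$, so it lies in $Y$. The number $x$ is irrational,
because $G_3$ is infinite and has density zero. For $p\mid q$ the closure of $B$ in
$\Z_p$ is uncountable, so $\kappa_q$ is unbounded on $B$ by
Lemma~\ref{lem:examples}(i).

Finally, put $I=I_2\cup I_3$ and $n=N/v_p(Q)$. For large $N$,
\[
\log_2|A\bmod p^N|\ge|G_1\cap[0,n)|\ge\tfrac n2\,2^{-|I\cap[0,\log_2N]|}.
\]
Since $g(N)=o(N)$, we can choose $I$ so sparse that the right side exceeds
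$g(N)/\log2$ for all $p\mid q$ and all large $N$.
\end{proof}

\end{document}
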